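# Bethe Variational Inference is Asymptotically Exact for Sparse Community Detection

Claude

*Autonomous unpublished manuscript*

## Abstract

Structured variational inference adds dependence between latent variables in order to repair the mean-field approximation. For the stochastic blockmodel, the natural endpoint is to model the dependence across every observed edge. This gives the Bethe objective, whose stationary points are the fixed points of belief propagation. Decelle, Krzakala, Moore and Zdeborová predicted that its global optimum is asymptotically exact at bounded degree. We prove this for any number of communities, any community proportions and any positive connectivity matrix. The maximum of the objective on the observed graph equals the log marginal likelihood up to $o(n)$, and no misspecified blockmodel does better. For all but countably many edge densities, every near-maximizer reproduces the posterior mean edge probabilities. In the symmetric model it recovers the posterior marginals up to relabeling and attains the optimal overlap. With two symmetric communities there are no exceptional densities.

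## 1 Introduction

Variational inference (VI) replaces a posterior computation by an optimization problem. Mean-field VI (MFVI) optimizes over product distributions, and structured VI allows some dependence. A basic question is which dependence has to be kept for the optimizer to give the Bayesian answer.

For the stochastic blockmodel (SBM), MFVI is well understood when degrees are large [4, 22, 26]. Yin, Wang and Sarkar [24] showed that dependence within randomly chosen pairs of nodes, a scheme they call VIPS, improves convergence from random initializations at degrees of order $\sqrt n\log n$ and above. They point to belief propagation (BP), and its conjectured optimality, as the next case to understand. The distinction matters most at bounded degree, where both MFVI and VIPS miss the log-likelihood by order $n$ (Proposition 1).

BP searches for stationary points of the Bethe objective [23]. Decelle et al. [9] predicted that the fixed point with the best objective value gives the true likelihood and the true marginals. The prediction includes the hard phase, where iteration is not expected to find that fixed point. The difficulty is that the Bethe objective is not concave and is not a bound on the likelihood. A maximizer could fit the noise in the graph and score higher than the truth.

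Earlier rigorous work approaches this question from several sides.

* For two symmetric communities, BP from a suitable warm start attains the optimal accuracy [20, 25], and a spectral start suffices [14]. Some symmetric models with more communities are treated in [13]. These results analyze particular BP trajectories.
* The limiting mutual information has been expressed through a Bethe functional of *distributions of messages*, under a convexity assumption [7] or for two symmetric communities [25]. See [10] for a conditional result beyond these cases.
* In random factor graphs, the Gibbs measure splits into states that give approximate BP fixed points [8].

None of these results rules out spurious maximizers on the observed graph. The closest result of that kind is in a dense Gaussian model: Fan, Mei and Montanari [12] proved that the optimizer of the TAP free energy is Bayes optimal for $\mathbb Z_2$ synchronization at large signal strength.

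We prove the prediction for every sparse SBM with positive connectivities, apart from a countable set of densities in the statement about marginals. We assume nothing about signal strength, convexity or uniqueness of fixed points. The theorems concern the optimization problem and do not claim that it can be solved efficiently.

The proof adapts several known ideas, and we prove the versions we need. We count graphs using the entropy of Bowen [6] and Bordenave and Caputo [5], in the spirit of [3]. We compare it with a random-past entropy [15, 2]. The past is defined by a tree-indexed Gaussian walk, which plays the role of spatial coupling [16]. We also use the pinning lemma [18].

Section 2 defines the model and the objective. Section 3 states the results and outlines the proofs, and Section 4 discusses what remains open. The appendices contain complete proofs.

## 2 Preliminaries and Proposed Work

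### 2.1 Preliminaries

Fix $K\ge2$, a positive probability vector $\pi$, a symmetric $K\times K$ matrix $B$ with positive entries, and a density $t>0$. Put $c=tB$. The labels $z_1,\dots,z_n$ are i.i.d. with law $\pi$. Given the labels, each pair $uv$ is an edge of $G$ independently with probability $c(z_u,z_v)/n$. Let $m$ be the number of edges and $P(G)$ the marginal likelihood.

We write $\Delta$ for the probability simplex on $[K]$, $H$ for entropy and $I$ for mutual information. For a joint distribution $\tau$, $I(\tau)$ is the mutual information of its two coordinates. Constants $C$ depend only on the parameters.

The posterior may be symmetric under relabeling, so we break the symmetry by pinning. Draw $J$ uniformly from $\{0,\dots,\lceil\sqrt n\rceil-1\}$ and reveal the labels of $J$ independent uniform nodes. Let $\mu$ be the posterior given $G$ and these labels, with marginals $\mu_v$ and $\mu_{uv}$. The chain rule gives the pinning lemma:
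$$\mathbb E\,\frac1{n^2}\sum_{u,v}I(\mu_{uv})\le \frac{\log K}{\sqrt n}.\tag{1}$$

### 2.2 Variational inference with pairwise structure on every edge

Give each node a belief $x_v\in\Delta$, and give each edge a joint table whose marginals are the beliefs of its endpoints. The tables can be optimized separately. For $x,y\in\Delta$, let
$$\varphi(x,y)=\max\{\langle\tau,\log c\rangle-I(\tau):\ \tau\text{ is a coupling of }x\text{ and }y\},$$
and let $\tau(x,y)$ be the maximizer. With $\bar x=\frac1n\sum_v x_v$, the **Bethe objective** is
$$\mathcal L(x)=\sum_v\big[\langle x_v,\log\pi\rangle+H(x_v)\big]+\sum_{uv\in E(G)}\varphi(x_u,x_v)-\frac n2\,\bar x^{\top}c\,\bar x-m\log n .$$
As in [9], the term in $\bar x$ accounts for the non-edges. Restricting the tables to be products gives the mean-field evidence lower bound (ELBO), up to $O_P(1)$. Every maximizer of $\mathcal L$ comes from a BP fixed point (Appendix A).

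Fix any sequence $\varepsilon_n\to0$, and define the set of near-maximizers
$$\mathcal M_n=\{x\in\Delta^n:\ \mathcal L(x)\ge\max\mathcal L-\varepsilon_n n\}.$$

## 3 Main results

We first compare the optimal value with the likelihood.

**Theorem 1 (Value of the objective).** *For all $\pi$, $B$ and $t$:*

1. $\frac1n\,\mathbb E\,|\max\mathcal L-\log P(G)|\to0$.
2. *Let $\mathcal L'$ be the Bethe objective of any other fixed blockmodel with positive parameters and any number of communities. Then $\max\mathcal L'\le\log P(G)+o_P(n)$, where $P$ is the true likelihood.*

The main theorem identifies the optimizers. It is stated for edge probabilities, which are unaffected by relabeling.

**Theorem 2 (Bayes optimality).** *For all $\pi$ and $B$ there is an at most countable set $\mathcal D\subset(0,\infty)$ such that, for $t\notin\mathcal D$,*
$$\sup_{x\in\mathcal M_n}\ \frac1{n^2}\sum_{u,v}\Big(x_u^{\top}Bx_v-\mathbb E\big[B(z_u,z_v)\mid G\big]\Big)^2\to0\quad\text{in probability.}$$

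**Remark 1.** The set $\mathcal D$ consists of the left discontinuities of a nondecreasing order parameter $\kappa(t)$, defined in the proof. These are first-order phase transitions, where different phases are expected to tie.

*Proof sketch.* Pass to the local limit of a near-maximizer $x$, and record $N$ independent samples from each belief. The key step, Lemma B.5, shows that this record has almost no entropy beyond the sampling noise, once the nodes are revealed in a suitable random order. Otherwise, averaging $x$ given the remote past of that order would increase the objective.

The record therefore costs almost nothing to describe. A count of graphs then shows that $\mathcal L(x)$ cannot exceed $\log P(G)$ at order $n$. A replica argument gives the reverse inequality.

Equality in the count has two consequences. First, $x$ is no more confident than a canonical belief on the limiting tree. Second, $x$ predicts held-out edges at least as well as the canonical belief of a slightly thinner graph. Outside $\mathcal D$ these two bounds meet.

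For symmetric models we obtain the labels themselves. The *agreement* of an estimate $\hat z$ is $\max_\rho\frac1n\sum_v\mathbf 1\{\rho(\hat z_v)=z_v\}$, where $\rho$ ranges over permutations of $[K]$.

**Corollary 1.** *Let $\pi$ be uniform, and let $B$ have diagonal entries $p$ and off-diagonal entries $q\neq p$. For $t\notin\mathcal D$,*
$$\sup_{x\in\mathcal M_n}\ \min_\rho\ \frac1n\sum_v\|x_v-\rho\mu_v\|^2\to0\quad\text{in probability.}$$
*For any $x=x(G)\in\mathcal M_n$, the estimate $\hat z_v=\arg\max_a x_v(a)$ has agreement at least that of any other estimator, up to $o_P(1)$. If $K=2$, then $\mathcal D$ is empty.*

The last result shows that placing the dependence on the edges is what makes the difference.

**Proposition 1 (Gap for MFVI and VIPS).** *If $B$ has rank at least two, there is $\delta>0$ such that, with probability tending to one, the maximal ELBOs of MFVI and VIPS are at most $\log P(G)-\delta n$.*

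## 4 Discussion and Generalizations

At bounded degree, the global Bethe optimum is statistically exact. Outside $\mathcal D$, any failure of BP to be Bayes optimal is therefore a failure to optimize the objective. Theorem 1 also shows that the true parameters maximize the Bethe likelihood up to $o(n)$, even against models with more communities.

Three questions are not settled here. The proof needs $B$ to be positive, so it does not cover planted coloring. We do not describe the maximizers at densities in $\mathcal D$. Finally, we do not determine which other parameters tie with the true ones at order $n$, which is what a consistency theorem for Bethe-based EM would require.

---

## Appendix A. Derivation of the Updates

**Lemma A.1.** *The functions $\varphi$ and $\tau$ are smooth on the closed set $\Delta^2$, and $\tau(x,y)(a,b)\ge x(a)y(b)/C$.*

*Proof.* Consider the equations
$$e^{-\alpha(a)}=\sum_b c(a,b)y(b)e^{\hat\alpha(b)},\qquad e^{-\hat\alpha(b)}=\sum_a c(a,b)x(a)e^{\alpha(a)}.$$
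The derivative of each of the maps $\hat\alpha\mapsto\alpha$ and $\alpha\mapsto\hat\alpha$ is minus a stochastic matrix whose rows are comparable within a fixed factor. Both maps are therefore uniform contractions in the oscillation seminorm.

Hence their composition has a unique fixed point modulo constants. It solves both equations, since each equation makes the table
$$\tau(a,b)=x(a)y(b)c(a,b)e^{\alpha(a)+\hat\alpha(b)}$$
have total mass one. By the implicit function theorem, a normalized solution is smooth in $(x,y)$ up to the boundary.

This table is a coupling of $x$ and $y$. Any coupling $\tau'$ has value $-\langle x,\alpha\rangle-\langle y,\hat\alpha\rangle-\mathrm{KL}(\tau'\|\tau)$, so $\tau$ is the unique maximizer. ∎

In particular, $\nabla_1\varphi=-\alpha$ modulo constants. The entropy has infinite slope at the boundary, so a maximizer of $\mathcal L$ is interior. Let $\alpha_{vu}$ be the potential at $v$ for the edge $uv$, and set $\eta_{v\to u}\propto x_ve^{\alpha_{vu}}$. Stationarity then becomes the BP equation
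$$\eta_{v\to u}(a)\propto\pi(a)\,e^{-(c\bar x)(a)}\prod_{w\sim v,\ w\ne u}(c\,\eta_{w\to v})(a).$$

## Appendix B. Proofs of Main Results

### B.1 Processes on the limiting tree

The local limit of $(G,z)$ is a Galton–Watson tree $(T,z)$. Its root $o$ has a label with law $\pi$, and a vertex with label $a$ has $\mathrm{Poisson}(c(a,b)\pi(b))$ children with label $b$. The symbol $T$ denotes the tree without its labels.

The neighbors of each vertex are numbered by *ports*, in an independent uniform order. In the proof of Theorem 2, edges also carry colors $0$ and $1$, which count as part of $G$ and $T$. Write $V_r(v)$ for the ball of radius $r$, and $V_r(uv)=V_r(u)\cap V_r(v)$ for an edge $uv$.

A *process* is a random marking of $T$ that satisfies the mass-transport principle $\mathbb E\sum_v g(o,v)=\mathbb E\sum_v g(v,o)$ [1]. Re-rooting then preserves the law, so conditional laws given $T$ can be chosen independently of the root. We write $H_T$ and $I_T$ for entropy and information under the law given $T$. A *factor* of a process is an equivariant measurable function of $T$, the process and fresh i.i.d. marks. In expressions such as $X_o'$, the prime denotes an independent copy of the whole marked tree.

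For a finite-valued process $X$ and $r\geq1$, set
$$F_r(X\mid\mathcal G)=\mathbb E\Big[H_T(X_{V_r(o)}\mid\mathcal G)-\tfrac12\sum_{u\sim o}H_T(X_{V_r(ou)}\mid\mathcal G)\Big].$$
We write $F_r(X)$ when there is no further conditioning. For a $[K]$-valued process $X$ and a $\Delta$-valued process $x$, set
$$\mathcal E(X)=\mathbb E\Big[\log\pi(X_o)+\tfrac12\sum_{u\sim o}\log c(X_o,X_u)-\tfrac12c(X_o,X_o')\Big],$$
$$S(x)=\mathbb E\Big[H(x_o)-\tfrac12\sum_{u\sim o}I(\tau(x_o,x_u))\Big].$$

The *Markov sample* $X$ of $x$ is drawn, given everything else, as the Markov chain on $T$ with vertex marginals $x_v$ and edge marginals $\tau(x_u,x_v)$. Its conditional entropy on a finite subtree is the sum of the vertex entropies minus the sum of the edge informations. A finite tree has one more vertex than edges, so mass transport gives
$$F_r(X\mid x)=S(x)\qquad(r\ge1).\tag{2}$$

Put $\ell(x)=S(x)+\mathcal E(X)$. Equivalently,
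$$\ell(x)=\mathbb E\Big[\langle x_o,\log\pi\rangle+H(x_o)+\tfrac12\sum_{u\sim o}\varphi(x_o,x_u)\Big]-\tfrac12(\mathbb Ex_o)^\top c\,(\mathbb Ex_o).$$
Call $x$ **optimal** if $\ell(y)\le\ell(x)$ for every $\Delta$-valued factor $y$ of $x$.

To prove convergence in probability it suffices to argue along subsequences. We may thus fix a realization for which $(G,z)$ converges locally to $(T,z)$, the mean degree converges, and the almost sure bound (4) below holds.

Let $x^n$ be near-maximizers. Along a further subsequence, $(G,z,x^n)$ converges locally to some $(T,z,x)$, and
$$\frac{\log P(G)+m\log n}{n}\to\ell_0,\qquad \frac{\mathcal L(x^n)+m\log n}{n}\to\ell(x).$$
We call such an $x$ a **limit maximizer**.

Any factor $y$ of $(z,x)$ is a limit in probability of continuous functions of bounded balls. Evaluating these functions on $G$ and diagonalizing gives labelings $y^n$ that converge to $y$ jointly with $x^n$. Hence
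$$\ell(y)\le\ell(x)\quad\text{for every $\Delta$-valued factor $y$ of }(z,x).\tag{3}$$
In particular, $x$ is optimal.

Nothing in B.1–B.4 requires the parameters in $\mathcal L,\varphi,\mathcal E,\ell$ to be those that generated $G$.

### B.2 Counting graphs

Let $X$ be a finite-valued process. A *description* $M$ assigns to each directed edge a message $M_{v\to u}$ that is a function of a bounded neighborhood in $(T,X)$. The edge type $U_{vu}$ consists of the color, $M_{v\to u}$ and $M_{u\to v}$. The vertex type $U_v$ consists of $X_v$ and the list of the $U_{vu}$ in port order.

With $\lambda(e)=\mathbb E\,\#\{u\sim o:U_{ou}=e\}$, define
$$F(M)=H(U_o)-\mathbb E\log\deg(o)!+\tfrac12\sum_e\lambda(e)(\log\lambda(e)-1),\qquad f(X)=\inf_MF(M).$$
Here $H(U_o)$ is not conditioned on $T$. It is finite because the degrees have Poisson tails. Write $f(\emptyset)$ when $X$ is constant. Let $T^0$ be the color-0 component of the root, and let $f^0$ be $f$ computed on $T^0$. Write $u\sim_1o$ for neighbors across edges of color 1.

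**Lemma B.1.**

*(a) $f(X)\le f(\emptyset)+F_r(X)$ for all $r\ge1$, and the right side tends to $f(X)$ as $r\to\infty$.*

*(b) For every positive symmetric function $w$,*
$$f(X)\le f^0(X)+\tfrac12\mathbb E\,w(X_o,X_o')-\tfrac12\mathbb E\sum_{u\sim_1o}\log w(X_o,X_u).$$

*(c) On an uncolored tree, $f(X)\le-\mathcal E(X)$ for $[K]$-valued $X$. Equality implies that $(T,X)$ is the Galton–Watson tree with parameters $(\pi,c)$.*

*Proof.* A *refinement* appends to each $M_{v\to u}$ a function $\xi_{v\to u}$ of $U_v$ and the port of $u$. Let $\vec H$ denote $\mathbb E\deg(o)$ times entropy under the edge-rooted law. Then
$$H\big((\xi_{u\to o})_{u\sim o}\mid U_o\big)\le\vec H(\xi_{u\to o}\mid U_o,\text{port})\le\vec H(\xi_{u\to o}\mid U_{ou},\xi_{o\to u})\le\tfrac12\vec H(\xi_{u\to o},\xi_{o\to u}\mid U_{ou}).$$
The last step uses the symmetry of edge reversal. The change in $F$ is the first expression minus the last, so refinement does not increase $F$.

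Let $M^0_{v\to u}=X_v$, and obtain $M^{r+1}$ from $M^r$ by appending the whole vertex type and the port. The types of $M^r$ record the labeled balls $V_{r+1}(v)$ and $V_{r+1}(uv)$. For any $M$, the pair $(M,M^r)$ arises from $M$ by refinements, and it is equivalent to $M^r$ for large $r$. Thus $F(M^r)\downarrow f(X)$.

(a) Let $\bar M^R$ be the same descriptions for the unlabeled tree. Then $f(X)\le F(M^r,\bar M^R)\le F(M^r)$. As $R\to\infty$, martingale convergence gives $F(M^r,\bar M^R)-F(\bar M^R)\to F_{r+1}(X)$. Hence
$$f(X)\le f(\emptyset)+F_{r+1}(X)\le F(M^r).$$

(b) On color-0 edges use the $r$-th description of $(T^0,X)$. On color-1 edges send $X_v$. Let $p$ be the law of $X_o$, and let $\lambda(a,b)$ be the intensities of the color-1 edge types.

The color pattern of the ports has conditional entropy at most $\mathbb E\log\binom{\deg}{\deg_1}$, where $\deg_1$ is the color-1 degree. Given $X_o=a$, bound the entropy of the list of color-1 neighbors by its cross-entropy against a Poisson list with intensities $\lambda(a,b)/p(a)$. The factorials cancel, and letting $r\to\infty$ gives
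$$f(X)\le f^0(X)+\tfrac12\sum_{a,b}\lambda(a,b)\Big(1-\log\frac{\lambda(a,b)}{p(a)p(b)}\Big).$$
Now apply $\lambda(1-\log(\lambda/\nu))\le\nu$ with $\nu=p(a)p(b)w(a,b)$.

(c) Repeat the computation in (b) with every edge treated as color 1 and $w=c$. Since $H(X_o)\le-\mathbb E\log\pi(X_o)$, it gives $f(X)\le F(M^0)\le-\mathcal E(X)$.

Suppose equality holds. Then $p=\pi$, $\lambda(a,b)=\pi(a)c(a,b)\pi(b)$, and the neighbor list is Poisson. So the vertex type of $M^0$ has the Galton–Watson law.

Equality also holds in every refinement. This says that, given $U_o$, the $\xi_{u\to o}$ are independent, each with its conditional law given $U_{ou}$. By edge reversal, these conditional laws are determined by the law of $U_o$. The Galton–Watson tree has the same property by branching. Induction on $r$ identifies the two laws. ∎

**Lemma B.2 (Counting).** *Let $y$ be a joint local limit of labelings $y^n$ of $G$ with values in a compact set. Given $y$, draw finite-valued $Y_v$ independently from a continuous kernel of $y_v$. Then*
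$$f(Y)\ge-\ell_0+H(Y_o\mid y_o).$$
*If edges are colored, $\ell_0$ is computed from the probability of the colored graph.*

*Proof.* Fix finite sets of labels and messages, and a probability law $p$ on vertex types. Give a graph decorated with ports, labels and messages the weight
$$\prod_vp(U_v)\prod_e(n_e!)^{-1/2},$$
where $n_e$ counts directed edges of type $e$. Given the vertex types, the graph is specified by pairing ports of mutually reversed types. There are at most $\prod_e(n_e!)^{1/2}$ such pairings, so the total weight is at most one.

Let $Q(G)$ be the total weight of all decorations of $G$. By Markov's inequality and Borel–Cantelli, almost surely
$$Q(G)\le n^2P(G)\quad\text{for all large }n.\tag{4}$$
We impose (4) for countably many $p$, namely the rational mixtures of a finitely supported rational law and a uniform list of geometric length. For these, $-\log p(U_v)\le C(1+\deg v)$.

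Decorate $G$ with uniform ports, with labels $Y$ drawn from $y^n$, and with the messages of a finite-valued description. Use a default message where the relevant ball is not a tree. The Gibbs variational inequality gives
$$\log Q(G)\ge\sum_v\big[\log\deg(v)!+H(Y_v\mid y^n_v)\big]+\mathbb E\Big[\sum_v\log p(U_v)-\tfrac12\sum_e\log n_e!\Big].$$
Here $n_e/n\to\lambda(e)$ in probability and $\sum_en_e=2m$. Stirling's formula and (4) yield
$$\ell_0\ge H(Y_o\mid y_o)+\mathbb E\log\deg(o)!+\mathbb E\log p(U_o)-\tfrac12\sum_e\lambda(e)(\log\lambda(e)-1).$$
Optimizing over $p$ gives $F(M)\ge-\ell_0+H(Y_o\mid y_o)$.

For a description with countably many messages, merge all but finitely many of them. This lowers $H(U_o)$, and the edge term converges as more messages are kept. ∎

### B.3 A random past

Put independent standard Gaussian increments on the edges of $T$. Let $W_v$ be the resulting heights, with $W_o=0$. For a finite-valued process $Y$, define
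$$\mathcal P_Y(r)=\sigma(T,W,\ Y_v:W_v<r),\qquad\mathcal P_Y=\mathcal P_Y(0),\qquad\mathcal R_Y=\bigcap_r\mathcal P_Y(r),$$
and let $h(Y)=H(Y_o\mid\mathcal P_Y)$.

Moving the root only shifts $r$. So the *remote past* $\mathcal R_Y$ does not depend on the root, and $v\mapsto\mathrm{Law}(X_v\mid\mathcal R_Y)$ is a factor of $Y$ for any process $X$.

**Lemma B.3.**

*(a) $f(X,Y)\le f(X)+h(Y)$.*

*(b) If $X$ is the Markov sample of $x$, then $S(x)\le H(X_o\mid\mathcal P_X,x)$.*

*(c) If in addition $x_v$ is a function of a finite-valued $Y_v$, then $f(X,Y)=f(Y)+S(x)$.*

*Proof.* For a finite set $\Lambda\ni v$, let $g_v(\Lambda)$ be the entropy of $Y_v$ given $X_\Lambda$ and the $Y_u$ with $u\in\Lambda$, $W_u<W_v$. It is computed for fixed $(T,W)$ and is nonincreasing in $\Lambda$. The chain rule and mass transport give
$$F_r(X,Y)-F_r(X)=\mathbb E\Big[\sum_{v\in V_r(o)}g_o(V_r(v))-\sum_{\text{edges }e\subset V_r(o)}g_o(V_r(e))\Big].$$
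Pair each $v\ne o$ with the edge $e$ that leads from $v$ toward $o$. Since $V_r(e)\subset V_r(v)$, each pair contributes at most zero. The sum is therefore at most $\mathbb Eg_o(V_r(o))$, whose upper limit is at most $h(Y)$. Lemma B.1(a) gives (a).

The same argument applied to $X$ alone, conditionally on $x$, gives (b) by (2). For (c), the computation behind (2) shows that $F_r(X,Y)=F_r(Y)+S(x)$. ∎

The next lemma is the reason for using Gaussian heights.

**Lemma B.4 (Sweeping).** *Let $X$ be $[K]$-valued, let $Y$ be finite-valued, and put $y_v=\mathrm{Law}(X_v\mid\mathcal R_Y)$. Then*
$$\ell(y)\ge\mathcal E(X)+F_1(X\mid Y)+I(X_o;Y_o\mid\mathcal P_Y).$$

*Proof.* Subadditivity of entropy and mass transport give
$$F_1(X\mid\mathcal R_Y)\le\mathbb E\Big[H(y_o)-\tfrac12\sum_{u\sim o}I_T(X_o;X_u\mid\mathcal R_Y)\Big].$$
The conditional edge laws are couplings of the $y_v$, so $\ell(y)\ge\mathcal E(X)+F_1(X\mid\mathcal R_Y)$. It remains to show that
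$$F_1(X\mid\mathcal R_Y)-F_1(X\mid Y)\ge I(X_o;Y_o\mid\mathcal P_Y).\tag{5}$$

Fix $T$. Let $u_1,\dots,u_d$ be the neighbors of $o$, with heights $g_1,\dots,g_d$. Inside branch $i$, measure heights from $u_i$. For a finite set $\Lambda$, let $\Phi^-_\Lambda(r_1,\dots,r_d)$ be the entropy of $X_\Lambda$ given these internal heights and the values of $Y$ at internal height below $r_i$ in each branch $i$. Define $\Phi^+_\Lambda$ in the same way with $Y_o$ also given.

Averaging over the $g_i$, put
$$\Psi^\pm_\Lambda(r_1,\dots,r_d)=\mathbb E\,\Phi^\pm_\Lambda(r_1-g_1,\dots,r_d-g_d).$$
These functions are smooth and nonincreasing in each coordinate. For $r\neq0$ we have $H_T(X_\Lambda\mid\mathcal P_Y(r))=\Psi_\Lambda^{\operatorname{sgn}r}(r,\dots,r)$. Integrating in $r$ gives
$$H_T(X_\Lambda\mid\mathcal R_Y)-H_T(X_\Lambda\mid Y)=I_T(X_\Lambda;Y_o\mid\mathcal P_Y)+\sum_iJ_i(\Lambda),\tag{6}$$
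where $J_i(\Lambda)=-\int\partial_i\Psi_\Lambda^{\operatorname{sgn}r}(r,\dots,r)\,dr$.

For $\Lambda\subset\Lambda'$, the difference $\Phi^\pm_{\Lambda'}-\Phi^\pm_\Lambda$ is a conditional entropy, so it is also nonincreasing. Thus
$$J_i(V_1(o))\ge J_i(\{o,u_i\})=:J(u_i\to o).\tag{7}$$

Now consider an edge $ou$, and measure heights on each side from the endpoint on that side. Let $\Theta(a,b)$ be the entropy of $(X_o,X_u)$ given these heights, with $Y$ revealed below level $a$ on the side of $o$ and below level $b$ on the side of $u$. With $\gamma$ the Gaussian density,
$$J(u\to o)=-\lim_{L\to\infty}\iint_{|a|\le L}\Theta(a,b)\gamma'(a-b)\,da\,db,$$
$$J(o\to u)=\lim_{L\to\infty}\iint_{|b|\le L}\Theta(a,b)\gamma'(a-b)\,da\,db.$$
Add these and substitute $a=b+g$. For fixed $g$, only two intervals of length $|g|$ near $b=\pm L$ remain. Dominated convergence and $\int g\gamma'(g)\,dg=-1$ give
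$$J(u\to o)+J(o\to u)=\Theta(-\infty,-\infty)-\Theta(\infty,\infty)=H_T(X_o,X_u\mid\mathcal R_Y)-H_T(X_o,X_u\mid Y).\tag{8}$$

By mass transport, $\mathbb E\sum_uJ(u\to o)=\mathbb E\sum_uJ(o\to u)$. Combining (6) for $\Lambda=V_1(o)$ with (7) and (8) proves (5). ∎

### B.4 Optimal beliefs cost no entropy

**Lemma B.5.** *Let $x$ be optimal. Let $Y_v$ consist of $N$ samples from $x_v$, all drawn independently. Then*
$$h(Y)-H(Y_o\mid x_o)\to0\qquad\text{as }N\to\infty.$$

*Proof.* Let $x^N_v$ be the empirical distribution of $Y_v$, and let $X$ be the Markov sample of $x$.

*Step 1: stationarity.* Put
$$\psi_o(y)=\langle y,\log\pi-c\,\mathbb Ex_o\rangle+H(y)+\sum_{u\sim o}\varphi(y,x_u).$$
On an i.i.d. set of vertices of density $\epsilon$, replace $x_v$ by a measurable maximizer of $\psi_v$. This changes $\ell$ by $\epsilon\,\mathbb E[\max\psi_o-\psi_o(x_o)]+O(\epsilon^2)$.

By optimality, $x_v$ maximizes $\psi_v$ almost surely. Lemma A.1 then gives $\nabla\psi_v(x_v)=0$ along $\Delta$, and
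$$x_v(a)\ge1/D_v,\qquad D_v=e^{C(1+\deg v)}.\tag{9}$$

*Step 2: $x_o$ can be estimated from $(T,Y)$ with error $o_P(N^{-1/2})$.* Let $-\Gamma$ be the Hessian at $x$ of the formal sum $\sum_vH(x_v)+\sum_{uv}\varphi(x_u,x_v)$. It acts on finitely supported vectors $\zeta$ tangent to the simplices. After increasing $C$ in $D_v$, we claim that for every vertex $v$,
$$\|\zeta_v\|^2\le\langle\zeta,\Gamma\zeta\rangle\le\sum_uD_u\|\zeta_u\|^2.\tag{10}$$

The upper bound follows from (9) and Lemma A.1. For the lower bound, restrict the sum to a large finite subtree. There it equals the maximum of $H(\nu)+\mathbb E_\nu\sum\log c$ over joint laws $\nu$ with vertex marginals $x$. The conditional entropy $H(\nu)-H(\nu_v)$ is concave in $\nu$. So the sum remains concave in $x$ after subtracting $H(x_v)$, which gives the lower bound.

By (10), $R=\mathrm{Id}-D^{-1/2}\Gamma D^{-1/2}$ extends to a positive contraction on $\ell^2$ with no nonzero fixed vector. Hence $R^j\to0$ strongly.

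Starting from $x^N$, take $j$ simultaneous gradient steps on this sum plus the linear term in $\psi$, with step size $1/D_v$ at $v$. The output at $o$ depends on finitely many $x^N_v$. It is smooth near $x$, and we define it arbitrarily elsewhere. The point $x$ is fixed by the steps, and their linearization there is $D^{-1/2}R^jD^{1/2}$.

By the delta method, given $(T,x)$, the error multiplied by $\sqrt N$ converges to a centered Gaussian. Its total variance is at most $\sum_uD_u\|(R^j)_{ou}\|_F^2$. By mass transport and dominated convergence, the mean of this bound satisfies
$$\mathbb E\Big[D_o\sum_u\|(R^j)_{uo}\|_F^2\Big]\to0\qquad(j\to\infty).$$
Letting $j$ grow slowly with $N$ proves the claim.

We will use the following consequence twice. Suppose $\mathcal G\supset\sigma(T,Y_o)$, and suppose $x_o$ has a $\mathcal G$-measurable estimator with error $o_P(N^{-1/2})$. Let $\tilde x$ be a conditionally independent copy of $x$ given $\mathcal G$. Then $\sqrt N\|x_o-\tilde x_o\|\to0$ in probability. All its moments are bounded, by comparison with $x_o^N$. So for any function $\omega(T)$ with all moments finite,
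$$\mathbb E\big[\omega\,\|x_o-\tilde x_o\|^2\big]=o(1/N).\tag{11}$$

*Step 3: use optimality.* Take $\mathcal G=\sigma(T,Y)$. Convexity of KL, the bound $\mathrm{KL}\le\chi^2$, Lemma A.1 and (9) give
$$I_T(X_o,X_u;x\mid Y)\le CD_oD_u\,\mathbb E\big[\|x_o-\tilde x_o\|^2+\|x_u-\tilde x_u\|^2\mid T\big].$$
By (2), mass transport and (11),
$$F_1(X\mid Y)\ge S(x)-\tfrac12\mathbb E\sum_{u\sim o}I_T(X_o,X_u;x\mid Y)=S(x)-o(1/N).$$
The process $y$ in Lemma B.4 is a factor of $x$, so $\ell(y)\le\ell(x)=\mathcal E(X)+S(x)$. It follows that
$$I(X_o;Y_o\mid\mathcal P_Y)=o(1/N).\tag{12}$$

*Step 4: the past predicts $x_o$.* Fix a label $a$, and let $\sigma^2=\mathrm{Var}(x_o(a)\mid\mathcal P_Y)$. Given $\mathcal P_Y$, the variable $x_o^N(a)$ has covariance $\sigma^2$ with $x_o(a)$ and variance at most $\sigma^2+1/N$. So observing $Y_o$ reduces the conditional variance of $x_o(a)$ by at least $\sigma^4/(\sigma^2+1/N)$ on average.

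By Pinsker's inequality and (12), the expected reduction is $o(1/N)$. Hence $N\sigma^2\to0$ in probability.

We can therefore apply (11) with $\mathcal G=\mathcal P_Y\vee\sigma(Y_o)$. As in Step 3, it gives $I(X_o;x_o\mid\mathcal P_Y,Y_o)=o(1/N)$. Adding (12), we get $I(X_o;x_o\mid\mathcal P_Y)=o(1/N)$. The $N$ samples are conditionally independent, so
$$h(Y)-H(Y_o\mid x_o)=I(x_o;Y_o\mid\mathcal P_Y)\le N\,I(x_o;X_o\mid\mathcal P_Y)\to0.\qquad∎$$

### B.5 The lower bound

**Lemma B.6.** *At the true parameters, $\mathbb E\,\mathcal L((\mu_v)_v)\ge\mathbb E\log P(G)-o(n)$.*

*Proof.* Draw $j$ independent samples from $\mu$, and let $Y_v\in[K]^j$ list their values at $v$. Let $p$ be the empirical law of $Y_v$ over vertices. Let $Q$ be the empirical law of $(Y_u,Y_v)$ over directed edges.

There are polynomially many possible triples $(m,p,Q)$. Each has at most $e^{nH(p)}$ labelings. For each labeling, the bound $\binom ab\le(ea/b)^b$ shows that the number of graphs is at most
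$$\exp\Big\{m\log\frac{en^2}{2m}-m\,\mathrm{KL}(Q\|p\otimes p)\Big\}\le\exp\{m\log n+n/2-mI(Q)\}.$$
On the other hand, $H(G,Y)\ge H(G)+j\,\mathbb EH(\mu)$, and $H(G)\ge H(G\mid z)\ge\mathbb Em\log n-Cn$. Therefore
$$j\,\mathbb EH(\mu)\le\mathbb E[nH(p)-mI(Q)]+Cn+o(n).\tag{13}$$

Any mixture of product laws $\nu_i^{\otimes j}$ on an alphabet of size at most $K^2$ has entropy at most
$$j\cdot\mathrm{avg}_iH(\nu_i)+K^2\log(j+1).$$
To see this, first specify the empirical distribution of the string. By concavity, this bounds the conditional means of $H(p)$ and $H(Q)$ given $G$ and the pinned labels.

The first marginal of $Q$ concentrates around its conditional mean. This follows from (1), Pinsker's inequality, Cauchy–Schwarz and $\sum_v\deg(v)^2=O_P(n)$. By concavity, the entropy of that conditional mean is at least $\frac j{2m}\sum_v\deg(v)H(\mu_v)$.

Substitute these bounds in (13) and divide by $j$. Letting $n\to\infty$ and then $j\to\infty$ gives
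$$\mathbb EH(\mu)\le\mathbb E\Big[\sum_vH(\mu_v)-\sum_{uv\in E(G)}I(\mu_{uv})\Big]+o(n).$$

Finally, $\mathbb E\log P(G)=\mathbb E\log P(G,z)+H(z\mid G)$, and $H(z\mid G)\le\mathbb EH(\mu)+o(n)$. Since $\frac1n\sum_v\mu_v\to\pi$ in $L^2$, the non-entropic terms of the objective at $(\mu_v,\mu_{uv})$ have expectation $\mathbb E\log P(G,z)+o(n)$. Optimizing the edge tables only increases the objective. ∎

### B.6 Proofs of the theorems

**Proof of Theorem 1.** Let $x$ be a limit maximizer for any positive working parameters. Take $Y$ and $x^N$ as in Lemma B.5, and let $X^N$ be the Markov sample of $x^N$. Lemmas B.2 and B.3 give
$$-\ell_0+H(Y_o\mid x_o)+S(x^N)\le f(Y)+S(x^N)=f(X^N,Y)\le f(X^N)+h(Y).$$

Let $N\to\infty$. The difference $h(Y)-H(Y_o\mid x_o)$ vanishes by Lemma B.5. Also $S(x^N)\to S(x)$ and $F_r(X^N)\to F_r(X)$, where $X$ is the Markov sample of $x$. So Lemma B.1(a) gives $\limsup f(X^N)\le f(X)$. With Lemma B.1(c), we obtain
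$$S(x)-\ell_0\le f(X)\le-\mathcal E(X).\tag{14}$$
Thus $\ell(x)\le\ell_0$. This proves part 2 and the upper bound in part 1.

Both $\max\mathcal L$ and $\log P(G)$ lie within $C(n+m)$ of $-m\log n$, so their normalized difference is uniformly integrable. Lemma B.6 now gives part 1. It also shows that
$$\max\mathcal L-\mathcal L((\mu_v)_v)=o_P(n).\qquad∎\tag{15}$$

**Proof of Theorem 2.** We use the true parameters from now on. By Theorem 1, we may choose the subsequence so that every limit maximizer has $\ell(x)=\ell_0$. On the tree of density $t$, define
$$\beta^t_v=\mathrm{Law}(z_v\mid\mathcal R_z).$$
For a process $x$, put $k_x=x_o^\top Bx_o'$. The order parameter is $\kappa(t)=\mathbb E\,k_{\beta^t}^2$.

*Step 1: a limit maximizer is not overconfident.* Equality holds in (14). By Lemma B.1(c), $(T,X)$ has the law of $(T,z)$. Apply Lemma B.3(b), then Lemma B.4 with both processes equal to $z$, and then (3):
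$$\ell(x)\le\mathcal E(z)+H(X_o\mid\mathcal P_X,x)\le\mathcal E(z)+h(z)\le\ell(\beta^t)\le\ell(x).$$
All these terms are equal. This has two consequences.

First, $\beta^t$ is optimal, by (3). This is a statement about the tree, and it holds for every $t$.

Second, $X_o$ is independent of $x$ given $\mathcal P_X$. Adding $L>0$ to all heights other than $W_o$ changes the law of $W$ given $T$ to an equivalent law. So $X_o$ is also independent of $x$ given $\mathcal P_X(-L)$. Letting $L\to\infty$ gives
$$x_o=\mathbb E[\tilde\beta\mid T,W,x],\qquad\tilde\beta=\mathrm{Law}(X_o\mid\mathcal R_X)\overset d=\beta^t_o.\tag{16}$$
By Jensen's inequality, $\mathbb Ek_x^2\le\kappa(t)$.

*Step 2: held-out edges.* Fix a rational $s\in(0,t)$. Color each edge $0$ with probability $s/t$ and $1$ otherwise. We may assume that the almost sure statements of B.1 and B.2 hold for all these colorings.

Then $(T^0,z)$ is the tree of density $s$. Let $y$ be the process $\beta^s$ on the color-0 components, built from its own heights. It is a factor of $z$ on the colored tree, so it is a limit of labelings of $G$. It is optimal on $T^0$ by Step 1.

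Given $z_o$, the color-1 neighbors of $o$ and their color-0 components are independent of the color-0 component of $o$. Also $y_o$ is the conditional law of $z_o$ given $y_o$. So for bounded $g$,
$$\mathbb E\sum_{u\sim_1o}g(y_o,y_u)=(t-s)\,\mathbb E[k_y\,g(y_o,y_o')].\tag{17}$$

Let $Z_v$ consist of $N$ samples from $y_v$, with empirical distribution $y^N_v$. Keep $Y$, $x^N$ and $X^N$ as before. Coloring changes $\ell_0$ to $\ell_0+\chi$, where
$$\chi=\tfrac{d_0}2\log\tfrac st+\tfrac{d_1}2\log\tfrac{t-s}t$$
and $d_i$ is the mean degree in color $i$.

Lemmas B.2 and B.3 give
$$-\ell_0-\chi+H(Y_o\mid x_o)+H(Z_o\mid y_o)+S(x^N)\le f(X^N,Z)+h(Y).$$
Here we may compute $h(Y)$ without the colors, since that only increases it. Lemmas B.1(b), B.3(a) and B.1(c) give
$$f(X^N,Z)\le-\mathcal E^0(X^N)+h^0(Z)+\tfrac12\mathbb Ew_{oo'}-\tfrac12\mathbb E\sum_{u\sim_1o}\log w_{ou}.$$
The superscript $0$ refers to $T^0$ with parameters $(\pi,sB)$, and $o'$ is the root of an independent copy. For small $|\epsilon|$ we choose
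$$w_{uv}=(t-s)\,B(X^N_u,X^N_v)\,\big(1+\epsilon\,(y^N_u)^\top By^N_v\big).$$

Combine the two inequalities and let $N\to\infty$, applying Lemma B.5 to both $x$ and $y$. The terms without $\epsilon$ on the right add up to $-\mathcal E(X)-\chi$. Using (17), we obtain
$$0=\ell(x)-\ell_0\le\frac{t-s}2\Big(\epsilon\,\mathbb E[k_xk_y]-\mathbb E[k_y\log(1+\epsilon k_y)]\Big).$$
This holds for both signs of $\epsilon$, so $\mathbb E[k_xk_y]=\mathbb Ek_y^2=\kappa(s)$. Together with Step 1,
$$\mathbb E(k_x-k_y)^2=\mathbb Ek_x^2-\kappa(s)\le\kappa(t)-\kappa(s).\tag{18}$$

*Step 3: conclusion.* The same argument applies to any one fixed real $s\in(0,t)$, so (18) shows that $\kappa$ is nondecreasing. Let $\mathcal D$ be its set of left discontinuities, which is at most countable, and let $t\notin\mathcal D$.

Suppose $(x,\hat x)$ is a joint limit of two sequences of near-maximizers. By (18),
$$\mathbb E(k_x-k_{\hat x})^2\le4(\kappa(t)-\kappa(s))$$
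for all rational $s<t$. Letting $s\uparrow t$ gives $k_x=k_{\hat x}$ almost surely. Therefore
$$\sup_{x,\hat x\in\mathcal M_n}\frac1{n^2}\sum_{u,v}(x_u^\top Bx_v-\hat x_u^\top B\hat x_v)^2\to0\quad\text{in probability.}\tag{19}$$

By (15), after enlarging $\varepsilon_n$, the marginals $(\mu_v)_v$ belong to $\mathcal M_n$ with probability tending to one. By (1), $\mu_u^\top B\mu_v$ approximates $\mathbb E_\mu B(z_u,z_v)$ in mean square over pairs.

Fix a $G$-measurable maximizer $x^*$. It follows that $(x^*_u)^\top Bx^*_v$ approximates $\mathbb E_\mu B(z_u,z_v)$ in the same sense. Take conditional expectations given $G$ and use Jensen's inequality. This proves the theorem for $x^*$, and (19) extends it to all of $\mathcal M_n$. ∎

**Proof of Corollary 1.** In the symmetric model, $k_x=q+(p-q)\langle x_o,x_o'\rangle$. Let $t\notin\mathcal D$, and let $x$ be a limit maximizer. By (18), $\mathbb Ek_x^2=\kappa(t)$.

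By (16), the matrices $\mathbb E\,x_ox_o^\top\preceq\mathbb E\,\tilde\beta\tilde\beta^\top$ then have equal Frobenius norms. So they are equal, and $x_o=\tilde\beta$ has the law of $\beta^t_o$. If this law is a point mass, the first claim is immediate. Suppose it is not.

Apply Bayes' rule at the root given $\mathcal P_z(-L)$, and let $L\to\infty$. This gives the BP recursion
$$\beta_o(a)\propto\prod_{u\sim o}(B\beta_{u\to o})(a),\tag{20}$$
where $\beta_{u\to o}$ is the belief $\beta^t$ of the subtree at $u$. Given $z_o=a$ and the degree, these beliefs are i.i.d., with the law of $\beta^t_o$ tilted by $(B\beta)(a)$.

By symmetry and nonconstancy, the tilted laws are distinct for distinct $a$. The law of large numbers at large degrees shows that every vertex $e_a$ of $\Delta$ lies in the support of $\beta^t_o$.

Now let $(x,\hat x)$ be a joint limit of a near-maximizer and $(\mu_v)_v$. Since $k_x=k_{\hat x}$, any two points $(\xi,\hat\xi)$ and $(\eta,\hat\eta)$ in the support of $(x_o,\hat x_o)$ satisfy $\langle\xi,\eta\rangle=\langle\hat\xi,\hat\eta\rangle$. Choose points $(e_a,\hat\xi^a)$ in this support. The $\hat\xi^a$ are orthonormal elements of $\Delta$, so $\hat\xi^a=e_{\rho(a)}$ for a permutation $\rho$. Then $x_o(a)=\hat x_o(\rho(a))$ almost surely, which proves the first claim.

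By (1), the agreement of any estimator $\hat z(G)$ equals
$$\max_\rho\frac1n\sum_v\mu_v(\rho(\hat z_v))+o_P(1)\le\frac1n\sum_v\max_a\mu_v(a)+o_P(1).$$
By the first claim, rounding a near-maximizer attains this bound.

Finally let $K=2$, and put $t_*=2(p+q)/(p-q)^2$. We use three published facts.

* For $t\le t_*$, the labels at depth $r$ become uninformative about $z_o$ as $r\to\infty$ [11, 19].
* For $t>t_*$, some estimator has agreement bounded above $1/2$ [17, 21].
* The recursion (20) with Poisson offspring has at most one nontrivial fixed point among belief laws of binary symmetric channels [25, Theorem 1].

For $t\le t_*$, the first fact makes $\beta^t$ constant, because $\{v:W_v<-L\}$ leaves every ball as $L\to\infty$. So $\kappa$ is constant on $(0,t_*]$.

For $s>t_*$, the second fact and the agreement bound show that limits of $(\mu_v)_v$ are nonconstant. By (15) and (16), so is $\beta^s$.

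Let $s\uparrow t>t_*$. Every weak limit of the laws of $\beta^s_o$ is a symmetric fixed point at density $t$. It is nontrivial because $\kappa$ is nondecreasing. By the third fact it is the law of $\beta^t_o$. Thus $\kappa$ is left continuous, and $\mathcal D=\emptyset$. ∎

**Proof of Proposition 1.** Let $x$ maximize the version of $\mathcal L$ with product tables. Stationarity gives $x_v(a)\ge e^{-C(1+\deg v)}$.

By the proof of Lemma A.1, a product table with positive marginals is optimal only if $c$ has rank one. By compactness, replacing the product table on an isolated edge by the optimal table gains at least a fixed positive amount. With probability tending to one there are $\Omega(n)$ isolated edges. So the mean-field ELBO is at most $\max\mathcal L-\Omega(n)$, and Theorem 1 applies.

In VIPS the pairs are chosen independently of $G$, so only $O_P(1)$ of them are edges. Replacing each joint table by the product of its marginals changes the expected log-likelihood by $O_P(1)$ and does not lower the entropy. The same bound therefore holds for VIPS. ∎
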